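# On complete curves in smooth algebraic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a smooth proper algebraic space over $\mathbb C$ contains many complete curves that miss a given closed subset of codimension at least two. Such a curve can be drawn through any finite subset of a fixed dense open set. In particular, in dimension at least two no point lies on all curves, which proves a conjecture stated by Kollár.

*Key words:* Moishezon manifold, algebraic space, complete curve.
*Mathematics subject classification (2020):* 14A20, 14E30, 14M22.

## 1. Introduction

This note is about curves in *general position* on smooth proper algebraic spaces over $\mathbb C$, that is, on Moishezon manifolds. By a *curve* on such a space we mean an integral closed subspace of dimension one, so it is automatically complete.

On a projective variety, general hyperplanes cut out curves that miss any given closed subset $Z$ of codimension at least two. An algebraic space need not carry a non-constant base point free linear system, and the conclusion can fail: there are singular algebraic spaces on which all curves pass through one point. Chow's lemma does not help directly. The preimage of $Z$ in a projective model usually contains divisors, and every complete intersection curve meets them.

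In his work on the Nash conjecture, Kollár states the conjecture that a *smooth* algebraic space never has a point lying on all its curves [8, 5.2]. He had treated dimension at most three in [6, 5.2.6], and he constructs curves in general position on spaces birational to $\mathbb P^n$ in [8, 5.3]. I know of no proof in general. We establish the following stronger statement in every dimension.

**Theorem.** *Let $X$ be a connected smooth proper algebraic space of positive dimension over $\mathbb C$, and let $Z\subset X$ be a closed subset of codimension at least two. Then there is a dense open subset $U\subset X\setminus Z$ such that every finite set of closed points of $U$ lies on a curve disjoint from $Z$.*

The proof uses the maximal rationally connected fibration. In its fibres we move rational curves away from $Z$, as Kollár does in [8, 5.3]. On its base we contract the divisors that are not hit by $X\setminus Z$, using the minimal model program [1]. Finally we lift curves from the base to $X\setminus Z$. For this we pass a single rational curve through *all conjugates* of suitable multisections, which reduces the lifting problem to weak approximation on a projective line.

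Villalobos-Paz [12] has applied the minimal model program to projective models of Moishezon spaces in order to obtain projectivity criteria. The method of flattening a fibration and then pulling back pluricanonical forms from the base is familiar from Campana's work [4].

We work over the complex numbers throughout. I do not know whether the theorem holds in positive characteristic, nor whether one can always take $U=X\setminus Z$.

## 2. A fibration with many rational curves

In this section we fibre a large open subset $W\subset X\setminus Z$ over a variety that is not uniruled. We then show that any finite set of points in a general fibre lies on a complete rational curve inside $W$.

**(2.1)** We may enlarge $Z$ as long as its codimension stays at least two. By Chow's lemma and resolution of singularities, there is a birational morphism $Y_0\to X$ from a smooth projective variety. After blowing up $Y_0$, its maximal rationally connected fibration [3], [9] is a surjective morphism $Y_0\to B_0$ of projective varieties with rationally connected general fibre. The base $B_0$ is not uniruled [5, Cor. 1.4]. We allow the base or the general fibre to be a point.

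By the flattening theorem [11, 5.2.2] and resolution, there is a birational morphism $B\to B_0$ from a smooth projective variety such that the strict transform $Y_1\subset Y_0\times_{B_0}B$ is flat over $B$. Let $Y\to Y_1$ be a projective resolution. We obtain morphisms
$$
X\xleftarrow{\ \pi\ }Y\xrightarrow{\ f\ }B ,
$$
where $\pi$ is birational, the general fibre of $f$ is rationally connected, and $B$ is not uniruled.

Since $X$ is normal, both $Y_1\to X$ and $Y\to X$ are isomorphisms outside a closed subset of codimension at least two in $X$. We add this subset to $Z$, put $W=X\setminus Z$, and regard $W$ also as an open subset of $Y$. Then $W$ is quasi-projective and $f\colon W\to B$ is *flat*. In particular, $f(W)$ is open in $B$.

**(2.2)** We claim that there are dense open subsets $X^\circ\subset X$ and $B^\circ\subset B$ such that $f$ induces a *proper* morphism $X^\circ\to B^\circ$. The usual argument for varieties applies, and we recall it.

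The fibres of $\pi$ are rationally chain connected. Indeed, since $X$ is smooth, $\pi$ is dominated, étale locally on $X$, by a sequence of blow-ups with smooth centres. The fibres of such a sequence are rationally chain connected, and so are their images.

Let $\Gamma\subset X\times B$ be the image of $Y$, and let $I\subset\Gamma$ be the closed subset where the projection $\Gamma\to X$ is not quasi-finite. The fibre of this projection over $x$ is $f(\pi^{-1}(x))$. Hence every closed point of the closed set $\operatorname{pr}_2(I)\subset B$ lies on a rational curve. Since $B$ is not uniruled, $B^\circ=B\setminus\operatorname{pr}_2(I)$ is nonempty. The part of $\Gamma$ over $B^\circ$ is proper over $B^\circ$, and it is quasi-finite and birational over $X$. By Zariski's Main Theorem it is an open subspace $X^\circ\subset X$, which proves the claim.

We shrink $B^\circ$ so that the following holds for each geometric point $b\colon\operatorname{Spec}\Omega\to B^\circ$, where $\Omega$ is any algebraically closed field. The fibres $Y_b$ and $X^\circ_b$ are smooth, proper and connected. The variety $Y_b$ is rationally connected, which is a deformation invariant property [7, IV.3.11]. The fibre $W_b$ is a dense open subset of both, and its complement $Z_b$ in $X^\circ_b$ has codimension at least two.

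**(2.3)** Fix such a geometric point $b$. We claim: *for any distinct points $x_1,\dots,x_N\in W_b(\Omega)$ there is a morphism $\mathbb P^1_\Omega\to W_b$ whose image contains them.*

This is clear if $W_b$ is a point. Otherwise we use that on a smooth projective rationally connected variety in characteristic zero, any finite set lies on a very free rational curve [7, IV.3.9]. So there are a morphism $g\colon\mathbb P^1\to Y_b$ and points $a_i$ with $g(a_i)=x_i$ such that $g^*T_{Y_b}$ is ample. After composing with a covering $\mathbb P^1\to\mathbb P^1$ of large degree and choosing one preimage of each $a_i$, we may assume that $g^*T_{Y_b}(-\sum a_i)$ is ample.

Put $h=\pi\circ g$. The map $g^*T_{Y_b}\to h^*T_{X^\circ_b}$ is generically bijective, so $h^*T_{X^\circ_b}(-\sum a_i)$ is ample as well. Consider the algebraic space of morphisms $\mathbb P^1\to X^\circ_b$ that send each $a_i$ to $x_i$ and have this ampleness property. Let $H$ be its connected component containing $h$. For every $h'\in H$ and every $a\in\mathbb P^1$ we have
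$$
H^1\bigl(\mathbb P^1,\ h'^*T_{X^\circ_b}(-a-\textstyle\sum a_i)\bigr)=0 .
$$
Hence $H$ is smooth, and so is the evaluation morphism
$$
H\times\bigl(\mathbb P^1\setminus\{a_1,\dots,a_N\}\bigr)\longrightarrow X^\circ_b .
$$
The preimage of $Z_b$ therefore has codimension at least two, and cannot dominate $H$. A general member of $H$ thus has its image in $W_b$, as claimed.

## 3. A projective model of the base

In this section we assume that $d=\dim B$ is positive, and we construct complete curves in $f(W)$. The obstacle is the union $D=D_1+\dots+D_s$ of the components of codimension one of $B\setminus f(W)$. The idea is that the smoothness of $X$ forces $D$ into the base locus of an adjoint divisor, so that $D$ can be contracted.

**(3.1)** We first show that for each $i$ there is a prime divisor $F_i\subset Y$ which dominates $D_i$ and has multiplicity one in $f^*D_i$.

The components of $f^*D_i$ that do not dominate $D_i$ have images of codimension at least two in $B$. A general complete intersection curve $C\subset B$ is smooth, misses these images, meets $B^\circ$, and meets $D_i$ transversally in some point $b$. For $d=1$ we take $C=B$.

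By the theorem of Graber, Harris and Starr [5, Thm. 1.1], a projective family over a smooth curve with rationally connected general fibre has a section. So the inclusion $C\subset B$ lifts to a morphism $\sigma\colon C\to Y$. The divisor $\sigma^*f^*D_i$ has multiplicity one at $b$. Since $Y$ is smooth, $\sigma(b)$ lies on exactly one component $F_i$ of $f^*D_i$, and this component has multiplicity one. It dominates $D_i$ by the choice of $C$.

As we are in characteristic zero, $f$ is then smooth at the generic point of $F_i$. Near this point, $f^*\omega_B\to\Omega^d_Y$ is the inclusion of a subbundle.

**(3.2)** Let $A\subset B$ be a smooth very ample divisor. Since $X$ is smooth, the restriction of $f^*\mathcal O_B(A)$ to $W$ extends to an invertible sheaf $\mathcal L$ on $X$. We have
$$
\pi^*\mathcal L=f^*\mathcal O_B(A)\otimes\mathcal O_Y(G)
$$
for some divisor $G$ supported on $Y\setminus W$. Let $c>0$ be an upper bound for the coefficients of $G$. Choose small rational numbers $t,\epsilon>0$ with $c\epsilon<t$ such that the pair $(B,\Delta)$ is Kawamata log terminal, where
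$$
\Delta=tD+\epsilon A .
$$
We claim: *if $m>0$ is an integer such that $mt$ and $k=m\epsilon$ are integers, then every section of $\mathcal O_B(m(K_B+\Delta))$ vanishes along $D$.*

We regard a nonzero section as a rational section $u$ of $\omega_B^{\otimes m}\otimes\mathcal O_B(kA)$ that is regular outside $D$. Since $f(W)$ is disjoint from $D$, the pull-back of $u$ is a regular section of
$$
(\Omega^d_X)^{\otimes m}\otimes\mathcal L^{\otimes k}
$$
over $W$. This sheaf is locally free and $Z$ has codimension at least two, so the section extends to $X$. Pulling it back along $\pi$, we see that $f^*u$ is a regular section of
$$
(\Omega^d_Y)^{\otimes m}\otimes f^*\mathcal O_B(kA)\otimes\mathcal O_Y(kG)
$$
on all of $Y$.

We now compute orders along the divisor $F_i$ from (3.1), and obtain $\operatorname{ord}_{D_i}(u)\ge-kc$. As a section of $\mathcal O_B(m(K_B+\Delta))$, therefore, $u$ vanishes along $D_i$ to order at least
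$$
mt-kc=m(t-c\epsilon)>0 .
$$

**(3.3)** A smooth projective variety that is not uniruled has pseudo-effective canonical class [2, Cor. 0.3]. Hence $K_B+\Delta$ is big. A projective Kawamata log terminal pair with big log canonical class has a log terminal model [1, Thm. 1.2]. This gives a birational map $\varphi\colon B\dashrightarrow V$ to a normal projective variety with the following properties:

1. The inverse of $\varphi$ contracts no divisor.
2. For sufficiently divisible $m$, the map $\varphi$ identifies the sections of $m(K_B+\Delta)$ with those of $m(K_V+\varphi_*\Delta)$.
3. The pair $(V,\varphi_*\Delta)$ is Kawamata log terminal, and $K_V+\varphi_*\Delta$ is nef and big.

By the base point free theorem [10, Thm. 3.3], $K_V+\varphi_*\Delta$ is semiample. If some $D_i$ were not contracted by $\varphi$, then by (3.2) its transform would be a fixed component of $|m(K_V+\varphi_*\Delta)|$ for all sufficiently divisible $m$. This is impossible, so $\varphi$ contracts every $D_i$.

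Let $B'\subset f(W)$ be the open subset where $\varphi$ is a local isomorphism, and regard it also as an open subset of $V$. Every prime divisor of $V$ is the transform of a prime divisor of $B$ different from the $D_i$, and hence meets $B'$. We conclude that *the complement of $B'$ in the projective variety $V$ has codimension at least two.*

**(3.4)** It follows that *every finite set of closed points of $B'$ lies on a complete irreducible curve contained in $B'$.* For $d=1$ we have $B'=V$. For $d\ge2$, blow up the given points on $V$ and take a general complete intersection curve of very ample divisors on the blow-up. This curve is irreducible and misses the preimage of $V\setminus B'$. It meets each exceptional divisor without being contained in it. Its image is the required curve.

## 4. A proof of a conjecture of Kollár

In this section we prove the theorem by lifting the curves of (3.4) to $W$. After a finite base change we find finitely many rational sections, at least one of which stays inside $W$ at any given point. We join them by a rational curve in the generic fibre, and then choose a point of that rational curve which stays inside $W$ everywhere.

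**(4.1)** If $B$ is a point, the theorem holds with $U=W$ by (2.3); we enlarge the given set to at least two points so that the morphism is not constant. Assume from now on that $\dim B>0$, and put
$$
U=W\cap f^{-1}(B'\cap B^\circ).
$$
Let $p_1,\dots,p_r\in U$ be closed points, where we may assume $r\ge1$. By (3.4) there are a smooth connected projective curve $C$ and a non-constant morphism $C\to B'$ whose image contains all the points $f(p_j)$. The generic point of $C$ maps to $B^\circ$.

The projection $W_C=W\times_BC\to C$ is flat, and it is *surjective* because $B'\subset f(W)$. Its generic fibre is geometrically integral by (2.2). Hence $W_C$ is an integral quasi-projective variety. For each $j$, choose a closed point $w_j\in W_C$ above $p_j$, and let $b_j\in C$ be its image.

**(4.2)** Any two closed points of $W_C$ lie on an integral closed subscheme of dimension one. So every closed point lies on one that dominates $C$. We call these subschemes *multisections*; they need not be complete. The image of a multisection misses only finitely many points of $C$. Since $W_C\to C$ is surjective, we can therefore choose finitely many multisections whose images cover $C$ and whose union contains $w_1,\dots,w_r$.

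Let $K$ be a finite Galois extension of $\mathbb C(C)$ into which their function fields embed, and let $C'\to C$ be the corresponding covering by a smooth projective curve. After enlarging $K$, we may assume that at least $r$ points of $C'$ lie above each $b_j$. For instance, adjoin an $r$-th root of a function that has a simple zero somewhere and is a unit at all the $b_j$. We choose *pairwise distinct* points $c_j\in C'$ above $b_j$.

Each embedding over $\mathbb C(C)$ of the function field of one of our multisections into $K$ gives a rational map $C'\dashrightarrow W$ over $B$. Let $\sigma_1,\dots,\sigma_N$ be the distinct maps obtained in this way. They have two properties:

(a) For each closed point $c\in C'$, at least one $\sigma_i$ is regular at $c$ as a map to $W$.

(b) For each $j$, at least one $\sigma_i$ is regular at $c_j$ with value $p_j$.

To see this, let $w$ be a closed point of one of the multisections, lying above $b\in C$, and let $\sigma$ be one of the rational maps from $C'$ to this multisection. Since $C'$ surjects onto its smooth projective model, $\sigma$ is regular with value $w$ at some point above $b$. The Galois group permutes the points above $b$ transitively. Hence at *every* point above $b$, some conjugate of $\sigma$ is regular with value $w$. This gives both (a) and (b).

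**(4.3)** The maps $\sigma_i$ are $K$-points of the fibre $W_K=W\times_B\operatorname{Spec}K$. We apply (2.3) over an algebraic closure of $K$. After replacing $K$ by a finite extension and choosing a suitable coordinate on $\mathbb P^1$, we obtain a morphism
$$
\rho\colon\mathbb P^1_K\longrightarrow W_K
$$
and elements $a_1,\dots,a_N\in K$ with $\rho(a_i)=\sigma_i$. Properties (a) and (b) survive this extension if we replace each $c_j$ by a point above it.

The morphism $\rho$ spreads out to a morphism
$$
(C'\setminus\Sigma)\times\mathbb P^1\longrightarrow W
$$
for some finite set $\Sigma\subset C'$, and we include $c_1,\dots,c_r$ in $\Sigma$. Every $a\in K$ defines a morphism $C'\to\mathbb P^1$. Hence the rational map $\rho(a)\colon C'\dashrightarrow W$ is regular outside $\Sigma$, *whatever the choice of $a$*.

**(4.4)** For each $c\in\Sigma$ we choose an index $i(c)$ as in (a), and for $c=c_j$ we choose it as in (b). We claim that if $a\in K$ is sufficiently close to $a_{i(c)}$ for the valuation at $c$, then $\rho(a)$ is regular at $c$ with the same value as $\sigma_{i(c)}$.

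Choose an affine open neighbourhood of $\sigma_{i(c)}(c)$ in $W$, and let $u_1,\dots,u_q$ generate its coordinate ring. The compositions $R_l=u_l\circ\rho$ are rational functions in one variable over $K$. They have no pole at $a_{i(c)}$, and their values there lie in $\mathcal O_{C',c}$. Rational functions are continuous for the valuation topology away from their poles. So for $a$ close to $a_{i(c)}$, the point $\rho(a)$ lies in our affine open set, and
$$
R_l(a)-R_l(a_{i(c)})\in\mathfrak m_c\qquad(l=1,\dots,q).
$$
This proves the claim.

The valuations at the finitely many points of $\Sigma$ are pairwise inequivalent. By the approximation theorem for valuations, a single element $a\in K$ satisfies all these conditions at once. Then $\rho(a)$ is a *morphism* $C'\to W$, and it sends $c_j$ to $p_j$. It is not constant, because it lifts the non-constant morphism $C'\to B$. Its image is a curve on $X$ that contains $p_1,\dots,p_r$ and is disjoint from $Z$. This proves the theorem.

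**(4.5)** Finally, let $X$ have dimension at least two, and let $P\in X$ be a closed point. The theorem applies to $Z=\{P\}$. Hence *a smooth proper algebraic space of dimension at least two over $\mathbb C$ has no point through which all curves pass*, as conjectured in [8, 5.2].
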